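\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sw}{\mathrm{Sw}}

\begin{document}

\title{Linear independence of the zeros of hyperelliptic zeta functions in every large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over any finite field of odd order, and in every sufficiently large genus, we construct hyperelliptic curves whose Frobenius angles are linearly independent. We also show that, over any finite field, the number of isogeny classes of Jacobians grows at least exponentially with the genus.
\end{abstract}

\section{Introduction}

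Let $X$ be a curve of genus $g$ over $\F_q$, and write the inverse zeros of its zeta function, with multiplicity, as $\sqrt q\,e^{\pm i\vartheta_1},\dots,\sqrt q\,e^{\pm i\vartheta_g}$. One says that $X$ {\it satisfies} LI if $\vartheta_1,\dots,\vartheta_g,\pi$ are linearly independent over $\Q$. Equivalently, its Jacobian has maximal angle rank \cite{DKZ}. This is the function field form of the hypothesis of Rubinstein and Sarnak \cite{RS}, and it is the standard assumption in the study of Chebyshev's bias \cite{Cha} and of the Mertens conjecture \cite{Hum} for curves.

For $q$ odd and $D\in\F_q[x]$ monic and squarefree of degree $2g+1$, let $X_D$ be the curve $y^2=D(x)$. The numerator of its zeta function is the quadratic Dirichlet $L$-function of $D$. LI is expected to be typical for these curves, although it fails infinitely often \cite{Li}. We show that, with $q$ fixed, it does occur in every large genus. Let $s(g)$ be the number of ones in the binary expansion of $g$.

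\begin{thm}\label{main}
There are absolute constants $g_0$ and $C$ such that the following hold for every odd $q$ and every $g\ge g_0$.

1. There are at least $q^{2g-C}g^{-Cs(g)}$ monic squarefree $D\in\F_q[x]$ of degree $2g+1$ such that $X_D$ satisfies {\rm LI}.

2. These curves have at least $2^{g/7}$ distinct zeta functions.
\end{thm}

For fixed $q$, the proportion of $D$ satisfying LI is therefore at least $\exp(-O(\log^2g))$.

Building on N.~Chavdarov \cite{Chav}, E.~Kowalski \cite{Kow} proved that LI holds for most curves in certain families of fixed genus as $q\to\infty$. A.~Bailleul, L.~Devin, D.~Keliher and W.~Li \cite{BDKL} extended this to the family of all $X_D$. These results require $q$ to be large in terms of $g$.

For fixed $q$, the earlier results that we know of concern weaker properties, namely simplicity of a proportion of the zeros \cite{BF} and non-vanishing at one given point \cite{BF,ELS}. Recently P.~Koymans, C.~Pagano and M.~Shusterman \cite{KPS} used $2$-adic methods to prove central non-vanishing for almost all $D$ of odd degree when $q\equiv1\bmod 8$. Combining Theorem \ref{main} with Kowalski's theorem, we get:

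\begin{cor}\label{allbut}
For all but finitely many pairs $(q,g)$ with $q$ odd and $g\ge1$, some hyperelliptic curve of genus $g$ over $\F_q$ satisfies {\rm LI}.
\end{cor}

Without the condition LI, the argument for Theorem \ref{main}.2 gives a better exponent and applies in every characteristic. Put $c_q:=\log q/\log 2q$.

\begin{thm}\label{count}
For every prime power $q$ and every $g\ge1$, the hyperelliptic curves of genus $g$ over $\F_q$ have at least $2^{c_qg-4}$ distinct zeta functions. Hence their Jacobians lie in at least that many isogeny classes.
\end{thm}

For odd $q$, the reduction modulo $2$ of the Weil polynomial of a hyperelliptic curve depends only on a partition of $2g+2$ \cite{Costa}, so it distinguishes only $\exp(O(\sqrt g))$ classes. We know of no earlier exponential lower bound.

We do not prove that LI holds for a positive proportion of $D$, and Theorem \ref{main} does not cover characteristic $2$.

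The proof of Theorem \ref{main} takes place at the prime $2$. We arrange that the Weil polynomial has one irreducible factor over $\Q_2$ for each binary digit $\ge4$ of $2g$, with prescribed wild ramification. The Galois group of $\Q_2$ then leaves no room for a relation. Several ingredients have well-known sources. Studying relations through Galois representations goes back to Girstmair; see \cite[\S2]{Kow}. Our matrix $R(u)$ is a polynomial version of R\'edei's matrix \cite{Red}, computed by $2$-descent \cite{Sch}. Its diagonal contains spin symbols in the sense of \cite{FIMR}. As in \cite{KPS}, we avoid estimating these and absorb them into the coefficients of a bilinear sum.

Our conventions are as follows. Curves are smooth, projective and geometrically connected, and we count elliptic curves as hyperelliptic. Except in the last proof, $q$ is odd. A {\it prime} is a monic irreducible polynomial in $\F_q[x]$. A {\it marked} prime is a prime $P$ with a chosen root $\theta_P$; its degree is $n_P$. For $a\in\F_{q^n}^\times$, we let $\ell_n(a)\in\F_2$ be $0$ if $a$ is a square and $1$ otherwise, and we put $\ell_P:=\ell_{n_P}$. The {\it digits} of an integer are the powers of $2$ in its binary expansion. The valuation $v$ of $\overline{\Q}_2$ satisfies $v(2)=1$. We write $u=1+T$ for two variables related in this way.

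\section{Preliminaries}

This section contains the local criterion for independence and the character sum estimates.

Let $G:=\mathrm{Gal}(\overline{\Q}_2/\Q_2)$, with its upper ramification groups $G^s$. We use the following facts on complex representations of $G$ with finite image (\cite[Ch.~VI]{Ser}, \cite[Ch.~1]{Katz}). Such a representation is a direct sum of subrepresentations with a single slope. The part of slope $0$ is the space of invariants of wild inertia. For $s>0$, the $G^s$-invariants are the sum of the parts of slope $<s$. The Swan conductor $\Sw$, which is the sum of the slopes with multiplicity, is an integer. If $K/\Q_2$ is totally ramified of degree $e$ with discriminant exponent $d$, and $\varepsilon$ is a character of its absolute Galois group, then
\begin{equation}\label{ind}
\Sw(\mathrm{Ind}_K\varepsilon)=d-(e-1)+\Sw(\varepsilon).
\end{equation}

\begin{lm}\label{disc}
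Let $K/\Q_2$ be totally ramified of even degree $e\ge4$. Suppose that a uniformizer $\varpi$ satisfies
\[
\varpi^e/2\equiv1+a\varpi^2+\varpi^3 \pmod{\varpi^4}
\]
for some integer $a$. Then the discriminant exponent of $K$ is $e+2$.
\end{lm}
\begin{proof}
Write $\varpi^e/2=\sum_{i<e}a_i\varpi^i$ with $a_i\in\Z_2$. Then $a_1$ is even and $a_3$ is odd. The different is generated by $e\varpi^{e-1}-2\sum ia_i\varpi^{i-1}$. The term with $i=3$ has order $e+2$ in $\varpi$, and all other terms have larger order.
\end{proof}

\begin{pr}\label{local}
Let $K=\Q_2(\alpha)$ be totally ramified of degree $e=2^k\ge4$ with discriminant exponent $e+2$. Assume that $q/\alpha$ is conjugate to $\alpha$. Let $Z$ be the set of conjugates of $\alpha$, and let $V$ be the space of functions $c:Z\to\Q$ with $c(q/\beta)=-c(\beta)$ for all $\beta\in Z$.

1. The number $\alpha^2/q$ is not a root of unity.

2. The $\Q$-representation $V$ of $G$ is irreducible of dimension $h:=e/2$.
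\end{pr}
\begin{proof}
Wild inertia is normal in the inertia group, with quotient of order prime to $2$. So its number of orbits on $Z$ is odd and divides $e$, and it acts transitively. Write $\Q^Z=\Q\oplus W\oplus V$, where $\Q\oplus W$ is the permutation representation on the $h$ pairs $\{\beta,q/\beta\}$. Every non-zero complex subrepresentation of $W\oplus V$ has Swan conductor at least $1$, and $\Sw(W)+\Sw(V)=3$ by (\ref{ind}).

1. The extension $K/\Q_2$ is not abelian. Otherwise $W\oplus V$ would be a sum of $e-1\ge3$ characters, all of Swan conductor $1$. By local class field theory the ramification index would be at most $[\Z_2^\times:1+4\Z_2]=2$. Since $\Q_2(\sqrt q,\mu_\infty)$ is abelian over $\Q_2$, the assertion follows.

2. If $h=2$ and $V$ is reducible, then $\Q^Z$ is a sum of characters and $K$ is abelian. So we may assume $h\ge4$.

We have $V=\mathrm{Ind}_{K^+}\varepsilon$, where $K^+=\Q_2(\alpha+q/\alpha)$ and $\varepsilon$ is the wildly ramified character of $K/K^+$. By (\ref{ind}), $\Sw(V)=\Sw(W)+\Sw(\varepsilon)$. Hence $\Sw(W)=1$ and $\Sw(V)=2$. It follows that $W$ is absolutely irreducible, of slope $1/(h-1)$. In particular $G$ is $2$-transitive on the pairs.

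The largest slope $s$ of $V$ is at least $2/h>1/(h-1)$. So $G^s$ fixes every pair, and acts by a sign on each of the $h$ corresponding lines in $V$. It acts non-trivially on one of these lines, hence on all of them, because it is normal in $G$. Thus $V$ has the single slope $2/h$, and a proper non-zero subrepresentation $V'$ must have dimension $h/2$.

Suppose that such a $V'$ exists over $\Q$. Take an orthonormal basis of $V$ on which $G$ acts by signed permutations, one vector in each line. The orthogonal projection $\Pi$ onto $V'$ is a rational symmetric matrix commuting with $G$. By $2$-transitivity its diagonal entries are $1/2$ and its other entries are $\pm b$ for a single $b\in\Q$. The identity $\Pi^2=\Pi$ gives $(h-1)b^2=1/4$. This is impossible, since $h-1\equiv3\bmod4$ is not a square.
\end{proof}

We next introduce the symbols that will control the ramification. Recall that a non-zero element of a finite field is a square if and only if its norm to a subfield is a square. If $n$ is a power of $2$, a non-square of $\F_{q^n}$ has degree exactly $n$ over $\F_q$.

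For a marked prime $Q$ with $4\mid n_Q$ and for $t\in\Z/4\Z$, put
\[
Q_t(x):=\prod_{\substack{0\le j<n_Q\\ j\equiv t\ (4)}}\bigl(x-\theta_Q^{q^j}\bigr)\in\F_{q^4}[x].
\]
If also $4\mid n_P$, define $(P,Q)_t:=\ell_P(Q_t(\theta_P))$. Here either $P\ne Q$, or $P=Q$ with the same marking and $t\ne0$.

\begin{lm}\label{recip}
1. We have $(P,Q)_t=(Q,P)_{-t}$.

2. If $P\neq Q$ and $n_Pn_Q$ is even, then $\ell_P(Q(\theta_P))=\ell_Q(P(\theta_Q))$.
\end{lm}
\begin{proof}
Taking norms, $(P,Q)_t=\ell_4(\mathrm{Res}(P_0,Q_t))$. Up to sign, this resultant is conjugate to $\mathrm{Res}(Q_0,P_{-t})$, and $-1$ is a square in $\F_{q^4}$. This proves 1. Both sides of 2 are $\ell_1(\mathrm{Res}(P,Q))$.
\end{proof}

For $4\mid n_P$, define the {\it spins} $\sigma_2(P),\sigma_3(P)\in\F_2$ by
\begin{equation}\label{spin}
\sum_{t=1}^3\Bigl((P,P)_t+\frac{n_P}4\ell_P(\theta_P)\Bigr)(u^t-1)\equiv\sigma_2(P)T^2+\sigma_3(P)T^3
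\end{equation}
in $\F_2[T]/(T^4)$. The coefficient of $T$ vanishes because $(P,P)_1=(P,P)_3$. Since $-1$ is a square in $\F_{q^{n_P}}$, the spins do not change when $\theta_P$ is replaced by $-\theta_P$.

Let $\chi_n$ be the quadratic character of $\F_{q^n}$. Weil's bound states that
\[
\Bigl|\sum_{\theta\in\F_{q^n}}\chi_n(f(\theta))\Bigr|\le(\deg f-1)q^{n/2}
\]
for squarefree non-constant $f\in\F_{q^n}[x]$.

\begin{lm}\label{weil}
Let $f_1,\dots,f_k\in\F_{q^n}[x]$ be non-constant, squarefree and pairwise coprime, of total degree $N$. The number of $\theta\in\F_{q^n}$ at which they are all non-zero and the $\ell_n(f_i(\theta))$ take prescribed values differs from $2^{-k}q^n$ by at most $2Nq^{n/2}$.
\end{lm}
\begin{proof}
Expand $2^{-k}\sum_\theta\prod_i(1\pm\chi_n(f_i(\theta)))$ and apply Weil's bound. The zeros of the $f_i$ contribute at most $N$.
\end{proof}

\begin{lm}\label{bil}
Let $n\ge8$ be a power of $2$, let $r\le4$, and let $n_1,\dots,n_r\in\{n,n/2\}$. Let $Y_i\subset\F_{q^{n_i}}$ be sets of non-squares. For $\theta_i\in Y_i$, let $P^i$ be the prime marked by $\theta_i$. The number of $(\theta_i)\in\prod Y_i$ for which the $P^i$ are distinct and all the symbols $(P^i,P^j)_t$, $i<j$, take prescribed values is
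\[
2^{-2r(r-1)}\prod|Y_i|+O\Bigl(n^{1/2}q^{-n/8}\prod q^{n_i}\Bigr),
\]
with an absolute implied constant.
\end{lm}
\begin{proof}
There are $O(nq^{-n/2}\prod q^{n_i})$ tuples with $P^i=P^j$ for some $i<j$. Expand the conditions in characters. In a non-trivial term, choose a pair $i<j$ which occurs and fix the other variables. We are left with a sum
\[
\Sigma=\sum_{\theta_i\in Y_i}\sum_{\theta_j\in Y_j}a(\theta_i)b(\theta_j)\chi_{n_i}(f_{\theta_j}(\theta_i)),\qquad |a|,|b|\le1,
\]
where $f_{\theta_j}$ is the product of the $P^j_t$ over a fixed non-empty set of $t$. The product $f_{\theta_j}f_{\theta_j'}$ is squarefree unless $\theta_j$ and $\theta_j'$ are conjugate. The Cauchy--Schwarz inequality in $\theta_i$ and Weil's bound give
\[
|\Sigma|^2\le q^{n_i}\bigl(nq^{n_j}q^{n_i}+2nq^{2n_j}q^{n_i/2}\bigr)\le3nq^{-n/4}q^{2n_i+2n_j}.\qedhere
\]
\end{proof}

\section{The Frobenius matrix and its $2$-adic factors}

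Let $D$ be monic and squarefree of degree $2g+1$. Let $J$ be the Jacobian of $X_D$, let $F$ be its Frobenius endomorphism, and let $f_D(u)$ be the characteristic polynomial of $F$. We express $f_D$ as a determinant, and then factor it over $\Q_2$ for suitable $D$.

For a root $\theta$ of $D$, put $e_\theta:=[(\theta,0)-\infty]\in J[2]$. These points generate $J[2]$, with the single relation $\sum e_\theta=0$. The Weil pairing, with values in $\F_2$, satisfies $\langle e_\theta,e_{\theta'}\rangle=1$ for $\theta\ne\theta'$ \cite[Ch.~IIIa]{Mum}. For a set $\Omega$ of roots, put $e_\Omega:=\sum_{\theta\in\Omega}e_\theta$ and $f_\Omega:=\prod_{\theta\in\Omega}(x-\theta)$. The next lemma is the usual formula of $2$-descent (cf.~\cite{Sch}).

\begin{lm}\label{descent}
Let $\theta\in\F_{q^n}$ be a root of $D$, and let $\Omega$ be a set of roots which is stable under $F^n$ and does not contain $\theta$. If $2z=e_\theta$, then
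\[
\langle F^nz-z,e_\Omega\rangle=\ell_n(f_\Omega(\theta)).
\]
\end{lm}
\begin{proof}
Work over $\F_{q^n}$. Pull back the isogeny $2:J\to J$ by the map $X_D\to J$ based at $\infty$, and push it out by $\langle\cdot,e_\Omega\rangle$. We obtain an \'etale double covering of $X_D$ which splits over $\infty$. By the definition of the Weil pairing, its geometric class is $e_\Omega$.

The covering obtained by adjoining $\sqrt{f_\Omega}$ has the same geometric class. It also splits over $\infty$, because $D$ and $f_\Omega$ are monic and $\deg D$ is odd. So the two coverings are isomorphic. Now compare the actions of Frobenius on their fibers over $(\theta,0)$.
\end{proof}

From now on $D=x\prod_{P\in\cP}P$, where $\cP$ is a set of distinct marked primes whose degrees are powers of $2$ greater than $1$.

\begin{pr}\label{matrix}
There is a matrix $R=(R_{PQ})_{P,Q\in\cP}$ over $\Z_2[u]$ with the following properties.

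1. The matrix $M(u):=\mathrm{diag}(u^{n_P}-1)-2R(u)$ presents the Tate module $T_2J$ as a $\Z_2[u]$-module, where $u$ acts as $F$. We have $\det M=f_D$.

2. Modulo $2$, we have $R_{PQ}(1)\equiv\ell_P(Q(\theta_P))$ for $P\ne Q$, and $R_{PP}(1)\equiv\ell_P((D/P)(\theta_P))$.

3. If $P\neq Q$ and $n_P,n_Q\ge4$, then $R_{PQ}\equiv\sum_t(P,Q)_tu^t \bmod (2,T^3)$.

4. If $n_P\ge4$, then $R_{PP}\equiv R_{PP}(1)+\sigma_2(P)T^2+\sigma_3(P)T^3\bmod(2,T^4)$.
\end{pr}
\begin{proof}
The $e_\theta$ with $\theta\ne0$ form a basis of $J[2]$, and the dual basis is $(e_\theta+e_0)$. Lift $e_{\theta_P}$ to $\gamma_P\in T_2J$. The elements $F^j\gamma_P$, $0\le j<n_P$, form a basis of $T_2J$, and $(F^{n_P}-1)\gamma_P$ is divisible by $2$. Define $R$ by
\[
(F^{n_P}-1)\gamma_P=2\sum_QR_{PQ}(F)\gamma_Q,\qquad\deg R_{PQ}<n_Q.
\]
The cokernel of $M$ is generated by $2g$ elements over $\Z_2$ and maps onto $T_2J$, so it is $T_2J$. As $\det M$ is monic, it equals $f_D$. This proves 1.

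Let $z\in J[4]$ be the image of $\gamma_P$. Then $2z=e_{\theta_P}$ and $F^{n_P}z-z=\sum_QR_{PQ}(F)e_{\theta_Q}$. Let $d$ divide $n_P$ and $n_Q$. Modulo $2$, the sum of the coefficients of the $u^j$ in $R_{PQ}$ with $j\equiv t\bmod d$ is $\langle F^{n_P}z-z,e_\Omega\rangle$. Here $\Omega$ consists of the $\theta_Q^{q^j}$ with $j\equiv t\bmod d$, together with $0$ if $n_Q/d$ is odd.

Take $d=1$. Lemma \ref{descent} gives 2; when $P=Q$ we first replace $\Omega$ by its complement, which does not change $e_\Omega$.

Take $d=4$. Unless $P=Q$ and $t=0$, the lemma shows that the sum of coefficients is $(P,Q)_t+\frac{n_Q}4\ell_P(\theta_P)$. Modulo $2$ we have $u^4-1\equiv T^4$ and $1+u+u^2+u^3\equiv T^3$. This gives 3, and 4 follows from (\ref{spin}).
\end{proof}

We now specify $\cP$. Assume $g\ge16$, and let $2n$ be the largest digit of $2g$, so that $n\le g<2n$. The set $\cP$ consists of
\begin{itemize}
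\item two primes $A_1,A_2$ of degree $n$;
\item two primes $B_1,B_2$ of degree $n/2$, if $n$ is a digit of $2g$;
\item one prime $S_m$ of degree $m$ for each digit $m\le n/2$ of $2g$.
\end{itemize}
The degrees add up to $2g$. We call the $A_i$ and $B_i$ {\it paired} and the $S_m$ {\it single}. The {\it links} are the ordered pairs $(A_1,A_2)$ and $(B_1,B_2)$, and the pairs $(A_1,S_m)$ with $m\ge4$ and $\sigma_3(S_m)=0$. Two primes are {\it linked} if they form a link in some order. We say that $\cP$ is {\it admissible} if the following hold, where conditions on absent primes are void.
\begin{itemize}
\item[(a)] $\ell_P(\theta_P)=1$ if $n_P\ge4$. Moreover $\ell_2(\theta_{S_2})=1$ if and only if $q\equiv3\bmod4$.
\item[(b)] $\ell_P(S_2(\theta_P))=0$ for $P\ne S_2$.
\item[(c)] $(P,Q)_t=(P,Q)_{t+2}$ for all $t$ and all distinct single $P,Q$ of degree $\ge4$.
\item[(d)] $((P,Q)_0,\dots,(P,Q)_3)=(1,1,0,0)$ for each link $(P,Q)$. If distinct $P,Q$ of degree $\ge4$ are not linked and one of them is paired, all $(P,Q)_t$ vanish.
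\item[(e)] $\sigma_2(A_1)=\sigma_2(A_2)$ and $\sigma_2(B_1)=\sigma_2(B_2)$.
\end{itemize}
Assume that $\cP$ is admissible. By Lemma \ref{recip} and Proposition \ref{matrix}, the matrix $R(1)$ is diagonal modulo $2$, with entries $\ell_P(\theta_P)$. For distinct $P,Q$ of degree $\ge4$, we also have, modulo $2$,
\begin{equation}\label{off}
\begin{aligned}
&R_{PQ}\equiv T,\quad R_{QP}\equiv T+T^2\bmod T^3&&\text{for a link }(P,Q),\\
&R_{PQ}\equiv0\bmod T^2&&\text{if $P,Q$ are not linked},\\
&R_{PQ}\equiv0\bmod T^3&&\text{if, further, one is paired.}
\end{aligned}
\end{equation}

\begin{pr}\label{factor}
For each digit $e\ge4$ of $2g$, the polynomial $f_D$ has a root $\alpha\in\overline{\Q}_2$ such that $\Q_2(\alpha)$ is totally ramified of degree $e$ with discriminant exponent $e+2$. We have $v(\alpha-1)=1/e$ if $e\le n/2$, and $v(\alpha-1)=2/e$ otherwise.
\end{pr}
\begin{proof}
Put $(m,c):=(e,0)$ if $e\le n/2$, and $(m,c):=(e/2,1)$ otherwise. Define
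\[
\Lambda:=\Z_2[[T,w]]/\bigl(T^m-2(1+\lambda)\bigr),\qquad\lambda:=T(c+w).
\]
This is a complete regular local ring of dimension $2$ with parameters $T,w$. Geometrically, it is a completed local ring of a blow-up, and $c$ selects the tangent direction $\lambda=cT$. We write $O(T^j)$ for an element of $T^j\Lambda$. Since $2$ is $T^m$ times a unit, signs do not matter modulo $T^4$.

Divide the row of $M$ indexed by $P$ by $2$ if $n_P\ge m$, and by $T^{n_P}$ otherwise. Call the resulting matrix $N$. For a power $k\ge2$ of $2$ we have $u^k-1\equiv T^k+2T^{k/2}\bmod4$. Hence, for $Q\ne P$,
\[
\begin{array}{lll}
n_P>m:&N_{PP}=1+O(T^2),&N_{PQ}=R_{PQ}+O(T^4);\\[2pt]
n_P=m:&N_{PP}=\lambda+T^{m/2}+\sigma_2(P)T^2+\sigma_3(P)T^3+O(T^4),&N_{PQ}=R_{PQ}+O(T^4);\\[2pt]
n_P<m:&N_{PP}=1+O(T^2),&N_{PQ}=O(T^3).
\end{array}
\]
All off-diagonal entries are $O(T)$.

Let $I$ be the set of primes of degree $m$ in $\cP$. The submatrix of $N$ indexed by $\cP\setminus I$ is invertible. Let $N'$ be its Schur complement, so that $\det N'$ is a unit multiple of $\det N$. For $P,Q\in I$, the difference $N'_{PQ}-N_{PQ}$ is the convergent sum of the terms
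\[
\pm\frac{N_{PP_1}N_{P_1P_2}\cdots N_{P_rQ}}{N_{P_1P_1}\cdots N_{P_rP_r}},\qquad r\ge1,\quad P_i\notin I,\quad P_i\ne P_{i+1}.
\]
Such a term is $O(T^4)$ if some $P_i$ has degree $<m$. Suppose that all $P_i$ have degree $>m$. A paired prime is not linked to any prime of larger degree. So, by (\ref{off}), the term is $O(T^4)$ if $P$ or $Q$ is paired. If $P=Q=S_m$, the term is $O(T^4)$ unless $r=1$, $P_1=A_1$ and $(A_1,S_m)$ is a link. In that case it is $T^2+T^3+O(T^4)$.

We can now describe $N'$. If $S=S_m$ is present, the definition of the links gives
\begin{equation}\label{single}
N'_{SS}=\lambda+aT^2+T^3+O(T^4)
\end{equation}
for some $a\in\{0,1\}$. If $I$ contains two paired primes, then $m\ge8$, and by (e) their block in $N'$ is
\[
\begin{pmatrix}\lambda+\sigma T^2&T\\T+T^2&\lambda+\sigma T^2\end{pmatrix}+O(T^3)
\]
for some $\sigma\in\{0,1\}$. The determinant of this block is
\begin{equation}\label{pair}
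T^2\bigl((c+w)^2+1+T+O(T^2)\bigr).
\end{equation}
If both blocks are present, the entries joining them are $O(T^3)$.

Suppose that $c=0$. The paired block, if present, is $T$ times an invertible matrix. Eliminating it changes (\ref{single}) by $O(T^5)$. So $f_D(1+T)$ is divisible in $\Lambda$ by an element
\[
\Delta=w+aT+T^2+O(T^3).
\]
The ring $\Lambda/(\Delta)$ is a complete discrete valuation ring with residue field $\F_2$ and uniformizer $T$. In this ring
\[
T^e/2=1+Tw\equiv1+aT^2+T^3\pmod{T^4}.
\]

Suppose that $c=1$. The entry (\ref{single}), if present, is $T$ times a unit. Eliminating it changes the paired block by $O(T^5)$. By (\ref{pair}), $f_D(1+T)$ is divisible by an element
\[
\Delta=w^2+T+O(T^2).
\]
Now $\Lambda/(\Delta)$ is a complete discrete valuation ring with residue field $\F_2$ and uniformizer $w$. In this ring $T=w^2\eta$ with $\eta\equiv1\bmod w^2$, and therefore
\[
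w^e/2=\eta^{-m}(1+T+Tw)\equiv1+w^2+w^3\pmod{w^4}.
\]

In both cases the fraction field $K$ of $\Lambda/(\Delta)$ is totally ramified of degree $e$ over $\Q_2$, and Lemma \ref{disc} gives its discriminant. The element $\alpha:=1+T$ is a root of $f_D$ with $v(\alpha-1)=1/m$. It generates $K$, since $w=(T^m/2-1)/T-c$.
\end{proof}

Let $f_e$ be the minimal polynomial over $\Q_2$ of the root just constructed. Comparing degrees, we have $f_D=\prod_{e\ge4}f_e$ if $g$ is even. If $g$ is odd, there is one more factor $f_2$, of degree $2$ and possibly reducible. If $\alpha$ is a root of $f_e$ with $e\ge4$, then $q/\alpha$ is a root of $f_D$ of the same degree, hence a root of $f_e$. Since $f_D(0)=q^g$, it follows that $f_2=u^2-au+q$ for some $a\in\Z_2$.

\begin{lm}\label{quad}
Suppose that $g$ is odd, and let $\alpha$ be a root of $f_2$. Then $\alpha^2/q$ is not a root of unity.
\end{lm}
\begin{proof}
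We have $f_D(1)=(-2)^{|\cP|}\det R(1)$. By Proposition \ref{factor}, the product $\prod_{e\ge4}f_e(1)$ has valuation $|\cP|-1$. Hence
\[
v(1+q-a)=1+v(\det R(1)).
\]
By (a), $\det R(1)$ is odd if $q\equiv3\bmod4$ and even if $q\equiv1\bmod4$. In both cases $v(a)=1$.

Suppose that $q/\alpha^2=\zeta$ is a root of unity. Then $a=\alpha(1+\zeta)$, so $v(1+\zeta)=1$ and $\zeta=1$. Thus $\alpha=a/2\in\Z_2^\times$ is a double root of $f_D$. As $F$ is semisimple, the cokernel $T_2J/(F-\alpha)$ of $M(\alpha)$ has rank $2$. On the other hand, $\alpha^{n_P}\equiv1\bmod8$ for all $P$, so $M(\alpha)/2\equiv R(1)\bmod2$. This matrix has corank at most $1$, a contradiction.
\end{proof}

\begin{thm}\label{crit}
If $\cP$ is admissible, then $X_D$ satisfies {\rm LI}.
\end{thm}
\begin{proof}
By Proposition \ref{local}.1 and Lemma \ref{quad}, no root $\alpha$ of $f_D$ has $\alpha^2/q$ equal to a root of unity. In particular $\alpha\ne q/\alpha$, and the roots are distinct. Let $V$ be the space of $\Q$-valued functions $c$ on the roots with $c(q/\alpha)=-c(\alpha)$. LI means that the $G$-equivariant map
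\[
V\to\overline{\Q}_2^\times\otimes_\Z\Q,\qquad c\mapsto\sum_\alpha\alpha\otimes c(\alpha)
\]
is injective.

We have $V=\bigoplus_eV_e$, where $e$ runs through the digits of $2g$ and $V_e$ consists of the functions supported on the roots of $f_e$. Each $V_e$ is irreducible of dimension $e/2$, by Proposition \ref{local}.2 for $e\ge4$ and trivially for $e=2$. These dimensions are distinct, so the kernel is a sum of some of the $V_e$. If it contained $V_e$, then $\alpha/(q/\alpha)$ would be a root of unity for every root $\alpha$ of $f_e$. Hence the kernel is zero.
\end{proof}

\section{Proofs}

It remains to produce many admissible sets and to tell their zeta functions apart. This takes three lemmas, after which we deduce the statements of the introduction. We keep the notation $g,n$ of the previous section.

\begin{lm}\label{singles}
The marked single primes can be chosen so that they satisfy {\rm(a)}, {\rm(b)} and {\rm(c)} among themselves, and $S_m(-x)\ne S_m(x)$ for all $m$. The number of choices is at least $\prod m^{-5}q^m$, where $m$ runs through the digits of $2g$ with $64\le m\le n/2$.
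\end{lm}
\begin{proof}
First let $m<64$. Take a non-square $\eta\in\F_{q^{m/2}}$ and put $\theta_{S_m}:=1+\sqrt\eta$. This element has degree $m$, and $\ell_m(\theta_{S_m})=\ell_{m/2}(1-\eta)$. In a field of odd order $r$ with quadratic character $\chi$, the identity $\sum_\eta\chi(\eta)\chi(1-\eta)=-\chi(-1)$ shows that the number of non-squares $\eta$ with $\chi(1-\eta)=\epsilon\in\{\pm1\}$ is
\[
\bigl(r-1-\epsilon(1-\chi(-1))\bigr)/4.
\]
This is positive unless $r=3$ and $\epsilon=1$. So we can satisfy (a).

Let $P\ne Q$ be two of these primes, of degree $\ge4$. The polynomials $Q_tQ_{t+2}$ and $S_2$ are polynomials in $(x-1)^2$ over $\F_{q^2}$. Their values at $\theta_P$ lie in $\F_{q^{n_P/2}}$, so they are squares in $\F_{q^{n_P}}$. This gives (b) and (c). The roots of $S_m$ are stable under $\theta\mapsto2-\theta$. If they were also stable under $\theta\mapsto-\theta$, they would be stable under translation by $2$, and the characteristic would divide $m$. So $S_m(-x)\neq S_m(x)$.

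For $m\ge64$ we proceed in increasing order of $m$. We require that $\theta=\theta_{S_m}$ be a non-square. We also require that $S_2(\theta)$, and all $Q_t(\theta)$ for the earlier primes $Q$ of degree $\ge4$, be non-zero squares. These conditions involve at most $4\log_2m$ polynomials, of total degree less than $m$. We discard the at most $q^{m/2}$ elements for which $-\theta$ is conjugate to $\theta$. By Lemma \ref{weil}, at least
\[
m^{-4}q^m-(2m+1)q^{m/2}\ge m^{-5}q^m
\]
choices remain.
\end{proof}

\begin{lm}\label{pairs}
Let $n$ be larger than a suitable absolute constant, and fix single primes as in Lemma \ref{singles}. There are at least $n^{-40}\prod_{P\text{ paired}}q^{n_P}$ choices of the marked paired primes for which $\cP$ is admissible.
\end{lm}
\begin{proof}
Let $\mathcal F$ consist of the polynomials $(S_m)_t$ for $m\ge4$, and of $S_2$ if it is present. The polynomials $x$, $f(x)$ and $f(-x)$, for $f\in\mathcal F$, are squarefree and pairwise coprime. Indeed, the single primes have distinct degrees and $S_m(-x)\ne S_m(x)$. There are at most $8\log_2n$ of these polynomials, of total degree at most $2n$.

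The conditions (b) and (d) between a paired prime $P$ and the single primes prescribe the values $\ell_P(f(\theta_P))$ for $f\in\mathcal F$. For $P\ne A_1$ the prescribed values are all zero. Consider the non-squares $\theta\in\F_{q^n}$ such that
\begin{itemize}
\item the $\ell_n(f(\theta))$ take the values prescribed for $A_1$, and
\item $\ell_n(f(-\theta))=0$ for all $f\in\mathcal F$.
\end{itemize}
By Lemma \ref{weil}, there are at least $n^{-8}q^n-4nq^{n/2}$ of them. So $\sigma_2$ is constant on a subset $Y_1$ of them with $|Y_1|\ge n^{-9}q^n$. Put $Y_2:=-Y_1$. The elements of $Y_2$ are non-squares which satisfy the conditions prescribed for $A_2$. They have the same spin $\sigma_2$ as the elements of $Y_1$.

Suppose that $B_1,B_2$ are present. In the same way we find a set $Y_3=Y_4$ of at least $n^{-9}q^{n/2}$ non-squares in $\F_{q^{n/2}}$, on which $\sigma_2$ is constant and all $\ell_{n/2}(f(\theta))$ vanish.

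Choose $\theta_{A_1},\theta_{A_2},\theta_{B_1},\theta_{B_2}$ in $Y_1,Y_2,Y_3,Y_4$ respectively. The only remaining requirements are that the paired primes be distinct and satisfy (d) among themselves. By Lemma \ref{bil}, the number of such choices is at least
\[
\bigl(2^{-24}n^{-36}-O(n^{1/2}q^{-n/8})\bigr)\prod_{P\text{ paired}}q^{n_P}.
\]
Since $q\ge3$, the assertion follows.
\end{proof}

In the next lemma $n$ is an arbitrary positive integer, and $P_\theta$ is the minimal polynomial of $\theta$.

\begin{lm}\label{anti}
Put $k:=\lfloor c_qn/2\rfloor$. Let $E$ be monic and squarefree with $n+\deg E$ odd. Assume that $E$ has at most one prime factor of each degree $\le k$. Then at most $4\cdot2^{-k}q^n$ elements $\theta$ of degree $n$ with $E(\theta)\ne0$ give a curve $X_{EP_\theta}$ with any prescribed zeta function.
\end{lm}
\begin{proof}
The zeta function determines the number of places of each degree. The finite places of degree $j$ come from the split and the ramified primes of degree $j$, and from the inert primes of degree $j/2$. The degrees of the ramified primes do not depend on $\theta$. By induction on $j$, the zeta function determines the number $i_j$ of inert primes of degree $j$.

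For $1\le j\le k$, let $Z_j$ be the product of the primes of degree $j$ which do not divide $E$. It is non-constant, since there are at least two primes of each degree. Its degree is at most $q^j$. A prime $Q\mid Z_j$ is inert if and only if $\mathrm{Res}(Q,EP_\theta)$ is a non-square in $\F_q$. Moreover $\mathrm{Res}(Q,P_\theta)$ is $(-1)^{jn}$ times the norm of $Q(\theta)$. Summing over $Q$, we obtain
\[
i_j\equiv\ell_n(Z_j(\theta))+\kappa_j\pmod2,
\]
where $\kappa_j$ does not depend on $\theta$.

The zeta function thus prescribes $\ell_n(Z_j(\theta))$ for $j\le k$. By Lemma \ref{weil}, the number of $\theta$ is at most $2^{-k}q^n+3q^{k+n/2}$. Finally $(2q)^k\le q^{n/2}$, by the choice of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
1. The digits $m<64$ of $2g$ add up to at most $62$. By Lemmas \ref{singles} and \ref{pairs}, there are at least $q^{2g-62}n^{-5s(g)-40}$ admissible choices of marked primes. A polynomial $D$ arises from at most $12\,n^{s(g)+2}$ of them, corresponding to the markings and to the labellings of primes of equal degree. Since $n\le g$, the assertion follows from Theorem \ref{crit}.

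2. By Lemma \ref{pairs}, we can fix all the primes except $A_1$ in such a way that at least $n^{-40}q^n$ values of $\theta_{A_1}$ give an admissible set. Put $E:=D/A_1$. Its prime factors of degree less than $n/2$ have distinct degrees, so Lemma \ref{anti} applies. We obtain at least $n^{-40}2^{c_qn/2-3}$ zeta functions. Now $n>g/2$ and $c_q/4\ge c_3/4>0.15$. Hence this number exceeds $2^{g/7}$ once $g$ is larger than an absolute constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{allbut}]
Only the genera $g<g_0$ remain. Let $p$ be the characteristic, and take a monic $f\in\Z[x]$ of degree $2g$ which is squarefree modulo $p$. Kowalski \cite[Proposition 1.1]{Kow} shows that the number of $t\in\F_q$ with $f(t)\ne0$ for which $y^2=f(x)(x-t)$ fails LI is $O(q^{1-\delta}\log q)$. Here $\delta>0$ and the implied constant depend only on $g$. This number is less than $q-2g$ for all but finitely many $q$.
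\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
For $n\ge2$, at least half of the elements of $\F_{q^n}$ have degree $n$. If $q$ is odd, apply Lemma \ref{anti} with $E=1$ and $n=2g+1$. We obtain at least $2^{k-3}\ge2^{c_qg-4}$ zeta functions.

Let $q$ be even. Put $n:=g+1$ and $k:=\lfloor c_qn\rfloor-1$. We may assume $k\ge1$, as the assertion is trivial otherwise. For $1\le j\le k$, let $Z_j$ be the product of all primes of degree $j$. A non-trivial $\F_2$-linear combination of the $Z_j'/Z_j$ has the form $Z'/Z$, with $Z$ squarefree, non-constant and of degree less than $2q^k$. In particular $Z'\ne0$. So fewer than $2(2q)^k\le q^n/2$ elements are zeros of one of these $Z'$. Hence there is a $\theta$ of degree $n$ such that the $k$ elements $Z_j'(\theta)/Z_j(\theta)$ are linearly independent over $\F_2$.

For $b\in\F_{q^n}^\times$, consider the curve
\[
y^2+y=\sum_{i=0}^{n-1}\frac{b^{q^i}}{x-\theta^{q^i}}.
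\]
The right side has $n$ simple poles and vanishes at $\infty$. So the genus is $n-1=g$, and $\infty$ splits. A prime $Q\ne P_\theta$ is inert if and only if $\mathrm{Tr}(bQ'(\theta)/Q(\theta))=1$, where $\mathrm{Tr}$ is the trace from $\F_{q^n}$ to $\F_2$. As in Lemma \ref{anti}, the zeta function determines the number of inert primes of each degree. It therefore determines the vector
\[
\bigl(\mathrm{Tr}(bZ_j'(\theta)/Z_j(\theta))\bigr)_{1\le j\le k}\in\F_2^k.
\]
Every non-zero vector occurs for some $b$. This gives at least $2^k-1\ge2^{c_qg-4}$ zeta functions.
\end{proof}

\end{document}
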